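\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\tA}{\widetilde{\mathcal A}}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\tw}{{\rm tw}}
\newcommand{\KD}{K^{\triangle}}

\begin{document}

\title{Tree-width and separators in random graphs from minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n$-vertex graph in a proper minor-closed class has tree-width $O(n^{1/2})$, and grids attain this bound. We show that typical graphs are far from this worst case. In every proper minor-closed class, almost all $n$-vertex graphs, labelled or unlabelled, have tree-width $O(n^{1/4}(\log n)^{3/4})$. The exponent $1/4$ is best possible: we determine the tree-width of the random labelled planar graph up to a power of $\log n$.
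\end{abstract}

\section{Introduction and statement of results}
\label{sec.intro}

Let $\cA$ be a class of graphs which is closed under taking minors and is \emph{proper}, that is, omits some graph. Write $\cA_n$ for its graphs on the vertex set $\{1,\ldots,n\}$, and $\tA_n$ for their isomorphism classes. The notation $R_n\in_u\cA$ or $R_n\in_u\tA$ indicates that $R_n$ is uniform on the corresponding set, which we assume is non-empty. An event holds \emph{with high probability} (whp) if its probability tends to 1 as $n\to\infty$.

McDiarmid~\cite{McD21} determines, under general conditions on the class, how often a given graph hangs from $R_n$ by a bridge, and how the small components of $R_n$ are distributed. His method is to detach and attach small graphs and to count the outcomes. Much less is known about the large-scale shape of $R_n$. Results of that kind have relied on an explicit decomposition of the class, as is available for planar or series-parallel graphs.

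Here we bound the size of the separators of $R_n$, with the best possible exponent, for all proper minor-closed classes at once. We too detach a piece of the graph and count outcomes, but our piece is large and has a long boundary.

We state the results in Sections~\ref{subsec.upper} and~\ref{subsec.lower}, and discuss earlier work in Section~\ref{subsec.related}. Sections~\ref{sec.slices} and~\ref{sec.charts} prepare the tools, from planar maps and from graph minors respectively. The upper bound is proved in Section~\ref{sec.upper} and the lower bound in Section~\ref{sec.lower}. Section~\ref{sec.concl} lists some questions.

\subsection{Tree-width of the random graph $R_n$}
\label{subsec.upper}

Let $\tw(G)$ denote the tree-width of $G$. By the separator theorems of Lipton and Tarjan~\cite{LT} and of Alon, Seymour and Thomas~\cite{AST}, each $G\in\cA_n$ has $\tw(G)=O(n^{1/2})$. This order is attained whenever $\cA$ contains the class $\cP$ of planar graphs. Our main theorem halves the exponent for almost all graphs in the class.

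\begin{theorem}\label{thm.upper}
Let $\cA$ be a proper minor-closed class of graphs, and let $R_n\in_u\cA$ or $R_n\in_u\tA$. For each $b>0$ there is a constant $C_0$ such that, for all sufficiently large $n$,
\[ \pr\big(\tw(R_n)\ge C_0\,n^{1/4}(\log n)^{3/4}\big)\le n^{-b}. \]
\end{theorem}

We do not assume that $\cA$ is addable or bridge-addable, or that it has a growth constant. Thus the theorem covers the graphs with no $K_t$ minor for every $t$, the linklessly embeddable graphs, and the unlabelled graphs embeddable in any given surface.

\begin{corollary}\label{cor.sep}
Let $R_n$ be as in Theorem~\ref{thm.upper}, and put $f(n)=n^{1/4}(\log n)^{3/4}$. Then whp the following statements hold.
\begin{description}
\item{(a)} For every non-negative weighting of the vertices of $R_n$, we can delete $O(f(n))$ vertices so that no component has more than half the total weight.
\item{(b)} Every square grid minor of $R_n$ has side $O(f(n))$.
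\item{(c)} A largest independent set of $R_n$ can be found, and $3$-colourability decided, in time $e^{O(f(n))}$, by algorithms which are correct on every input.
\end{description}
\end{corollary}

Parts (a) and (b) are standard consequences of a bound on tree-width. For (c), find a tree-decomposition of width $O(\tw(R_n))$ in time $2^{O(\tw(R_n))}n$ by~\cite{Kor}, and use dynamic programming.

\subsection{The random planar graph}
\label{subsec.lower}

Planar graphs show that Theorem~\ref{thm.upper} is sharp up to the power of the logarithm.

\begin{theorem}\label{thm.lower}
Let $R_n\in_u\cP$. Then whp $\tw(R_n)\ge n^{1/4}/(\log n)^{5}$.
\end{theorem}

Hence the random planar graph has tree-width $n^{1/4+o(1)}$, and no proper minor-closed class has a larger typical exponent.

\subsection{Related work}
\label{subsec.related}

The exponent $1/4$ was established for distances in random quadrangulations by Chassaing and Schaeffer~\cite{CS}. The closest precursor of Theorem~\ref{thm.upper} is due to Chapuy, Fusy, Gim\'enez and Noy~\cite{CFGN}. They prove that a random connected labelled planar graph has diameter $n^{1/4+o(1)}$, which implies that its tree-width is at most $n^{1/4+o(1)}$. Their proof uses the exact enumeration of planar graphs. The diameter cannot serve for a general class: random trees have diameter of order $n^{1/2}$, and a grid with an apex vertex has diameter 2. On the side of Theorem~\ref{thm.lower}, Le Gall and Paulin~\cite{LP} show that large random $2p$-angulations have no short cycle with large parts on both sides.

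Several of our tools are borrowed. Slices and their encoding by trees (Lemma~\ref{lem.bij}) are due to Bouttier and Guitter~\cite{BG1,BG2}. The re-rooting in Lemma~\ref{lem.close} is in the spirit of~\cite{FPS}, and symmetrisation of labelled trees is used in~\cite{AA}. Lemma~\ref{lem.rearr} is a variant of the irrelevant vertex argument for homogeneous walls~\cite{RS13,SST}, with a rerouting step as in~\cite{GST}. Long faces are excluded by adding edges inside them, an idea used in~\cite{MR}. The use of bags of small diameter in Lemma~\ref{lem.det} follows~\cite{DG}.

The main new step is an operation which cuts a slice out of a graph in $\cA$, keeps the graph in $\cA$, and loses only $O(\log n)$ bits of information.

\section{Slices and trees}
\label{sec.slices}

Throughout, $c$ and $C$ are positive constants which depend at most on $\cA$ and may change from line to line.

A \emph{dissection} is a connected plane graph, properly coloured black and white, in which each inner face is bounded by a 4-cycle (a \emph{square}) or a 6-cycle (a \emph{hexagon}). It is \emph{irreducible} if it is simple and the interior of each 4-cycle is a face. A \emph{closed} dissection is drawn in the sphere and has no outer face; it is irreducible if it is simple and each 4-cycle bounds a face.

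To \emph{cap} a face bounded by a cycle of even length at least 6, draw inside it a second cycle of the same length, join corresponding vertices, and join a new central vertex to alternate vertices of the second cycle. In a simple graph, the only 4-cycles this creates are the boundaries of the new squares.

Let $d\in\{1,3,5\}$. A \emph{$d$-slice} of \emph{height} $\ell\ge0$ is an irreducible dissection bounded by a cycle made up of
\begin{itemize}
\item an edge $AB$, the \emph{base}, with the slice on its left;
\item a path of length $\ell+d$ from $A$ to a vertex called the \emph{apex}, the \emph{left side};
\item a path of length $\ell$ from $B$ to the apex, the \emph{right side}.
\end{itemize}
We require that, once the base is deleted, the left side is a shortest path and the right side is the unique shortest path between its ends. A single edge $AB$, with apex $B$, is the \emph{trivial} 1-slice.

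We shall use the \emph{slice decomposition} of~\cite{BG1}. Let $v$ be a vertex of a connected plane bipartite graph $D$, and call the distance from $v$ the \emph{level}. Walk round the outer face with $D$ on the left, and from each corner follow the leftmost descending path to $v$. If a step $xy$ of the walk ascends, then the path from $y$ is $yx$ followed by the path from $x$. If it descends, then the two paths enclose a piece with base $xy$, and they coincide beyond its apex. Cutting along all the paths splits $D$ into these pieces, arranged cyclically round $v$. Each piece has the shortest-path properties of a 1-slice, and no descending edge leaves any of the paths on its left.

In this paper a \emph{tree} is a rooted plane tree with four kinds of vertex: \emph{squares} and \emph{stubs} have no children, \emph{forks} have two, and \emph{hexagons} have five. A stub must be a child of a hexagon. The root has \emph{label} 0. From left to right, the labels of the children of a fork differ from its own by $+1,-1$, and those of the children of a hexagon by $+2,+1,0,-1,-2$. The vertices are coloured black and white according to the parity of their labels, and the root may have either colour. The \emph{profile} of a tree records the root colour, the numbers of squares and of forks of each colour, and the numbers of hexagons and of stubs. Let $\tau(\pi)$ be the number of trees with profile $\pi$.

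The bijection in the next lemma is a special case of~\cite[Section 5]{BG2}. We give the proof since we need to follow the labels and colours.

\begin{lemma}\label{lem.bij}
There is a bijection between $3$-slices and trees, under which squares and hexagons correspond to squares and hexagons. If the least label is $-M$, then the height is $M$ or $M-1$, and it is $M$ when there are no hexagons. The number $\beta$ of black vertices not on the right side is
\begin{equation}\label{eqn.beta}
\begin{split}
\beta={}&\#\{\mbox{black squares}\}+2\#\{\mbox{white squares}\}+\#\{\mbox{stubs}\}\\
&-2\#\{\mbox{black forks}\}-3\#\{\mbox{hexagons}\}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We begin with an observation on gluing.
\begin{quote}
$(*)$ Let two simple graphs be glued along a path $\Sigma$. Suppose that levels in the first graph change by 1 along each edge, that $\Sigma$ descends, and that no other edge of the first graph descends from a vertex of $\Sigma$. Then each cycle of length at most 4 lies in one of the two graphs.
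\end{quote}
Indeed, any other cycle contains a path in the first graph which leaves $\Sigma$ and returns to it. If the levels of its ends differ by $\delta\ge1$, this path has length at least $\delta+2$. For total length at most 4 we need $\delta=1$, and then the rest of the cycle is an edge parallel to an edge of $\Sigma$, which is impossible.

In a slice of height $\ell\ge1$, let $B'$ follow $B$ on the right side. \emph{Rebasing} means taking $BB'$ as the new base. It is a bijection from non-trivial 1-slices to 3-slices. It is also a bijection onto the 5-slices from those 3-slices with $\ell\ge1$ in which every path from $B$ to the apex avoiding $AB$ and $BB'$ has length at least $\ell+4$. Both claims follow from the definitions and parity, once we note that a path from $A$ to $B$ avoiding $AB$ has length at least 3.

Now consider a 3-slice of height $\ell$. If $\ell=0$ it is a single square, and so is its tree. Otherwise there are two cases.

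\emph{Fork.} Suppose that some path from $B$ to the apex avoids $AB$ and $BB'$ and has length $\ell+2$. Cut along the leftmost such path. Once it meets a side of the slice, it follows that side. On its left we obtain a non-trivial 1-slice with base $AB$, which we rebase, and on its right a 3-slice with base $BB'$. These give the two children of a fork.

Conversely, take a non-trivial 1-slice with base $AB$ and a 3-slice with base $BB'$. Glue the right side of the first to the left side of the second, starting at $B$ and continuing as far as the shorter side goes. The result is irreducible by $(*)$. The distances to the apex in the two pieces (ignoring $BB'$) combine into a level function which changes by 1 along each edge except $BB'$, where it drops by 3. From each vertex of the new right side the only descending edge is the one along that side. Hence we have a 3-slice, and the glued path is the leftmost path described above.

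\emph{Hexagon.} In the remaining case we rebase to get a 5-slice. The rest of the face on its base has length at least 5, so it consists of five descending edges. Delete the base and apply the slice decomposition towards the apex. This gives five 1-slices. The trivial ones become stubs and the others are rebased. Conversely, any five 1-slices can be glued in a row, by $(*)$, and the base then added lies in no cycle of length less than 6.

This defines the bijection. In both cases the label increments are the changes in the level of the vertex $B$, and we give a tree vertex the colour of its $B$. The apex of a slice is the lowest apex of its pieces. By induction the height is therefore the maximum of $-\mbox{label}$ over squares and $-\mbox{label}-1$ over stubs. The least label occurs at a leaf, so the statement on heights follows.

Finally, let $\chi$ be 1 if $B$ is black and 0 otherwise. A square has $\beta=2-\chi$. For a fork the gluing gives $\beta=\beta_1+\beta_2-2\chi$. For a hexagon it gives $\beta=\beta_1+\cdots+\beta_5-3$, where $\beta_i=1$ for a stub. This yields~(\ref{eqn.beta}).
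\end{proof}

Tall slices are rare, uniformly over all profiles.

\begin{lemma}\label{lem.tail}
Let $T$ be uniform among the trees with a given profile, having at most $N$ vertices. For all positive integers $H$ and $L$,
\begin{align}
\pr(T\mbox{ has depth at least }4H)&\le 4N^2e^{-H(H-1)/2N},\label{eqn.depth}\\
\pr(\mbox{some label is at most }-L)&\le CN^2\exp\big(-c(L^4/N)^{1/3}\big).\label{eqn.tail}
\end{align}
\end{lemma}

\begin{proof}
Divide the non-root vertices into four sorts, according to their colour and the kind of their parent. Each has a sibling of the same sort. Fix a sort, and cut the edge above each vertex of that sort. This leaves pieces with vacant places, and a piece with a vacant place has at least two. Condition on the pieces, and assign the non-root pieces to the places by a uniform bijection. By the cycle lemma we obtain a tree with probability at least $1/N$. Given that we do, it has the conditional law of $T$, since the profile is unchanged.

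Start at a given piece, reveal its place, then reveal the place of the piece containing that place, and so on. After $j$ steps the visited pieces contain at least $j$ unused places, and choosing one of these would close a cycle. So the probability of making $H$ steps without a cycle is at most $\prod_{j<H}(1-j/N)$. A path of length $4H$ from the root contains $H$ vertices of one sort, and~(\ref{eqn.depth}) follows.

Reversing the order of the children of a vertex preserves the profile and the depth. Do this at each vertex independently with probability $\frac12$. The increments along each path then have independent uniform signs. If the depth is at most $4H$, Hoeffding's inequality bounds the probability in~(\ref{eqn.tail}) by $Ne^{-L^2/32H}$. Now take $H=\lceil(L^2N)^{1/3}\rceil$.
\end{proof}

Next we show that the material in a slice can be assembled into closed dissections in almost as many ways as into slices.

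\begin{lemma}\label{lem.close}
Let $\pi$ be a profile with between $3$ and $N$ vertices, with $g$ squares and $g'$ hexagons, and let $\beta$ be given by~(\ref{eqn.beta}). There are at least $\tau(\pi)/N^{C}$ edge-rooted irreducible closed dissections with the following properties: there are $g'$ hexagons, between $g$ and $g+C$ squares, and between $\beta+1$ and $\beta+C$ black vertices; and some black vertex lies on no hexagon.
\end{lemma}

\begin{proof}
Take a tree with profile $\pi$, and let $x$ be a leaf with least label $i$. Attach a new square above the root, re-root at $x$, and delete $x$.

Draw the edges at each fork and hexagon at equal angles. The label of a vertex is then the total left turning, in units of $60^\circ$, on the way to it from the root edge. Compare the path from $x$ to another leaf with the two paths from the old root. We see that a leaf with old label $j$ gets new label $j-i\pm3$, and that the new square gets label $-i$. So all new labels are at least $-3$.

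The same comparison shows that the label of every fork and every remaining old leaf changes by $i+1$ modulo 2. Choose the new root colour so that these vertices keep their colours. Then $\beta$ changes by at most 1, the number of hexagons is unchanged, and the number of squares rises by 0 or 1.

The new tree gives a 3-slice whose boundary has length 6, 8 or 10. Cap its outer face, which adds at least three black vertices lying on no hexagon, and root at the base. The original tree is recovered from the result and a bounded number of marks.
\end{proof}

\section{Charts}
\label{sec.charts}

In this section we find an irreducible dissection inside any graph in $\cA$ of large tree-width. We show that the graph determines this dissection locally, and that its contents may be rearranged without leaving $\cA$.

\subsection{Fine charts and their rigidity}

We identify a set $F$ of edges with the subgraph it forms, and let $\partial F$ be the set of vertices incident with edges both in and not in $F$. A \emph{chart} of a graph is a partition of its edges into an \emph{outer part} $E_0$ and non-empty \emph{cells} $F$ with $|\partial F|\le3$, together with a plane drawing of the \emph{incidence graph}. This is the bipartite graph joining each part to the \emph{nodes} in it, where a node is a vertex lying in more than one part.

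Let $K$ be simple and 3-connected. Call $F\subseteq E(K)$ \emph{prime} if $|\partial F|=3$ and no chart with outer part $E(K)\setminus F$ has more than one cell. This depends only on $F$ and $\partial F$. The incidence graph of three parts with boundaries of size at most 3 is planar unless it is $K_{3,3}$. Hence:
\begin{equation}\label{eqn.prime}
\parbox{0.85\textwidth}{if a prime set $F$ is split into two non-empty sets with boundaries of size at most 3, then both boundaries equal $\partial F$.}
\end{equation}
It follows that no edge of $F$ joins two vertices of $\partial F$. It also follows that $F$ is 2-connected, since each side of a separation of $F$ of order at most 1 would contain a vertex of $\partial F$ missing from the other. In particular $F$ contracts onto a triangle on $\partial F$.

A chart of $K$ is \emph{fine} if each cell is prime or a single edge, and a specified vertex $o$ lies in no cell. It is \emph{closed} if each cell is prime or a single edge, $E_0$ is empty, and a specified vertex $o$ lies in no prime cell.

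Given such a chart, colour the nodes black, put a white vertex in each face of the incidence graph, and join it to each corner at a node. The black and white vertices form a plane graph $Q$ with one face for each part. We take the face of $E_0$, if there is one, as the outer face. A cycle of $Q$ of length $2j$ gives a separation of $K$ of order at most $j$. Since $K$ is 3-connected, $Q$ is therefore an irreducible dissection. Its squares hold single edges and its hexagons hold prime cells.

Inside each square and hexagon draw an edge between each two of its black vertices, and merge parallel edges. Call the resulting plane graph $P$, and let $\KD=P\cup E_0$. We use this notation also when we start from an irreducible dissection and form $K$ by inserting edges and prime cells.

The \emph{depth} of a vertex of $Q$ is its distance from the outer face, taken as $\infty$ if $Q$ is closed. A vertex is \emph{deep} if its depth is at least 40. If $v$ has finite depth greater than $r+2$, its \emph{hull} of radius $r$ consists of the faces incident with a vertex at distance less than $r$ from $v$, together with all they enclose. The hull is a disc bounded by a cycle. The vertices of this cycle are at distance between $r$ and $r+2$ from $v$, both in $Q$ and in the hull.

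\begin{lemma}\label{lem.local}
Let $Q$ be irreducible, and suppose that $\KD$ has at least four vertices.
\begin{description}
\item{(a)} $K$ is $3$-connected if and only if $\KD$ is.
\item{(b)} If a node $x$ has depth at least $10$, then the faces of $P$ at $x$ are bounded by induced cycles. Deleting $x$ from their union leaves a cycle, the \emph{rim} of $x$, which contains all neighbours of $x$.
\item{(c)} If $K$ is $3$-connected and $\Gamma$ bounds a face of $P$ at a deep node, then $\KD-V(\Gamma)$ is connected. In particular, $K-V(F)$ is connected for each prime cell $F$ with a deep node.
\end{description}
\end{lemma}

\begin{proof}
(a) Replacing one side of a 3-separation by a triangle preserves 3-connectivity. Conversely, replace a triangle in a 3-connected multigraph by a prime cell $F$, and delete a set $X$ of at most two vertices. If $X$ has at most one vertex in $F$, then $F-X$ is connected and does the work of the triangle. Otherwise $X\subseteq V(F)$. Each component outside $F$ is then adjacent to all the remaining vertices of $\partial F$. Also, since $F$ came from a 3-connected graph, each vertex of $F-\partial F$ has three paths to $\partial F$ which share only their start. So the graph stays connected.

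(b) Let $x$ and $y$ be nodes of depth at least 4 on a common face of $P$. They have a common neighbour in $Q$. By irreducibility, the paths of length 2 between them form either one path or the boundary of a square. Every face of $Q$ containing $x$ and $y$ contains one of these paths, so all the edges drawn between $x$ and $y$ lie side by side. After merging there are two possibilities: $x$ and $y$ are non-adjacent and share just one face, or they share exactly the two faces on the edge $xy$. This gives (b).

(c) Each component of $\KD-V(\Gamma)$ meets the rim of a vertex of $\Gamma$. Removing $V(\Gamma)$ from such a rim leaves a path, and the paths for consecutive vertices of $\Gamma$ intersect. So there is one component. For the last statement take $\Gamma$ to be the triangle of $F$, and note that by (b) no other cell has the same three nodes.
\end{proof}

\begin{lemma}\label{lem.rigid}
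Take two charts of a simple $3$-connected graph $K$, both fine or both closed, with the same vertex $o$.
\begin{description}
\item{(a)} If $u$ is a deep node in both, then they have the same cells at $u$.
\item{(b)} If they are closed, then their dissections and cells agree, up to reflection.
\item{(c)} Let $v$ be a node of depth at least $r+m+50$ in both. Suppose that in the first chart all white vertices within distance $r+1$ of $v$ have degree at most $m$. Then the dissections and cells agree within distance $r$ of $v$, up to reflection.
\end{description}
\end{lemma}

\begin{proof}
(a) By symmetry it suffices to show that a prime cell $F$ at $u$ in the first chart is contained in a cell of the second. Let $Y=K-V(F)$. This graph is connected, contains $o$, and has a neighbour of each vertex of $\partial F$.

First, $F$ has no edge in the second outer part. Suppose that it has. In the second chart take the boundaries of the hulls of $u$ of radii 10, 20 and 30, and for each of them take the union of the cells whose faces meet it. We get three disjoint connected subgraphs which avoid $u$ and separate it from the outer part. Each of them meets both $F$ and $Y$, and so meets $\partial F$. Together with $u$ this gives four vertices in $\partial F$, a contradiction.

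Second, no cell $F'$ of the second chart crosses $F$. Suppose that $F\cap F'$, $F\setminus F'$ and $F'\setminus F$ are all non-empty, so that $F'$ is prime. The usual submodular inequalities give
\[ |\partial(F\cap F')|+|\partial(F\cup F')|\le6,\qquad |\partial(F\setminus F')|+|\partial(F'\setminus F)|\le6. \]
The set $\partial(F\cup F')$ separates $o$ from $F-\partial F$, so it has size at least 3. Thus $F\cap F'$, and one of the two differences, have boundaries of size at most 3. Applying~(\ref{eqn.prime}) to $F$ or to $F'$, we get $\partial F=\partial F'$. No edge of $F'$ joins two vertices of this set, so $F'\setminus F$ meets $Y$, and hence $F'$ contains all of $Y$. This is impossible, as $o$ is not in $F'$.

So if $F$ lies in no cell of the second chart, it is a union of at least two of them. In the second incidence graph, the parts meeting $Y$ and the nodes in $Y$ form a connected subgraph adjacent to all of $\partial F$. Contracting it gives a chart which shows that $F$ is not prime.

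(b) Starting at $o$ and applying (a) repeatedly, we see that all the cells agree. So the graphs $P$ agree, and by Whitney's theorem so do their embeddings. The embedded graph $P$ and the cells determine $Q$.

(c) By (b) we may assume that the charts are fine. Let $u$ be a node within distance $r$ of $v$ in both charts, and let $\Gamma$ bound a face of $P$ at $u$ in the first. Its length is at most $\max\{m,3\}$. Applying (a) along $\Gamma$, we see that the charts have the same cells at each of its vertices. So $\Gamma$ is also an induced cycle of deep nodes in the second chart.

Suppose that it does not bound a face there. Then it encloses a node adjacent to $\Gamma$, and $V(\Gamma)$ separates this node from $o$ in $K$. This vertex is also a node of the first chart. By Lemma~\ref{lem.local}(c) and the 2-connectivity of prime cells, it is joined to $o$ in $K-V(\Gamma)$, a contradiction.

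Thus the faces of $P$ at $u$ agree, and so the dissections agree round $u$. Now work outwards from $v$. Neighbouring nodes share faces, so one choice of orientation serves throughout.
\end{proof}

\subsection{Finding and rearranging a chart}

A \emph{torso} of a graph $J$ is a simple 3-connected graph $K$ on a subset of $V(J)$, such that each component of $J-V(K)$ has at most two neighbours in $V(K)$, and $xy\in E(K)$ exactly when $xy\in E(J)$ or $x,y$ are the neighbours of such a component. The torsos are the 3-connected components in Tutte's decomposition. A torso is determined by $J$ and any three of its vertices.

We use the Flat Wall Theorem~\cite{RS13} with linear bounds~\cite{DH,KTW}, as formulated in~\cite{SST}: \emph{if $G\in\cA$ and $\tw(G)\ge k\ge C$, then there is a set $Z$ of at most $C$ vertices such that $G-Z$ has a flat wall $W$ of height at least $ck$.} Flatness provides a chart of $G-Z$ whose outer part has no edge of $W$, and in which each cell is separated from the pegs on the perimeter of $W$ by at most three vertices. Consequently each cell has edges in at most $C$ \emph{segments} of $W$, that is, paths between consecutive branch vertices.

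\begin{lemma}\label{lem.chart}
Let $G\in\cA$ with $\tw(G)\ge k\ge C$. There are a set $Z$ of at most $C$ vertices, a torso $K$ of $G-Z$ and a fine chart of $K$, such that $P$ contains a wall of height at least $ck$ whose disc avoids the outer face of $Q$.
\end{lemma}

\begin{proof}
Take $Z$, $W$ and the chart above. The wall is a subdivision of a 3-connected graph, so its branch vertices lie in a torso $K$, and $G-Z$ contains a subdivision of $K$ which contains $W$. Restrict the chart to this subdivision.

Suppose that a subdividing vertex has its two edges in different parts, one of which is a cell $F$. Move the edge in $F$ to the other part. No boundary grows in size, and the incidence graph stays planar since any two nodes of $F$ are consecutive round $F$. By such moves we put each subdivided edge into a single part, and obtain a chart of $K$. It is still true that $E_0$ avoids $W$ and that each cell meets at most $C$ segments.

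Refine the cells as far as possible, keeping $E_0$ fixed. A chart which shows that a cell is not prime can be inserted in its place, after reflection if necessary. So each cell is now prime or a single edge.

Form the planar graph $P$ by replacing each cell by a clique on its nodes. The copy of $W$ in $K$ lies in a clique-sum of $P$ with graphs of bounded tree-width, one for each cell. Hence $\tw(P)\ge ck$, and $P$ contains a wall of height at least $ck$ by~\cite{RST}.

Finally choose a node $o$, in $E_0$ if $E_0$ is non-empty, and move all cells at $o$ into $E_0$. This contracts a connected subgraph of the incidence graph, so we get a fine chart. The outer face lies close to a single face of the wall, and a subwall of proportional height avoids it.
\end{proof}

We now put back the parts of $G$ which the torso hides. The \emph{filling} of a vertex $x$ of $K$ consists of $x$, its edges to $Z$, and the components of $G-Z-V(K)$ whose only neighbour in $K$ is $x$, with all their incident edges. The filling of an edge $xy$ of $K$ consists of the edge $xy$, if it is in $G$, and the components with neighbours $x$ and $y$, with all their incident edges. The filling of a cell is the union of the fillings of its edges and its non-node vertices; we record the cell along with it.

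Thus the filling of a node or cell meets the rest of $G$ only in $Z$ and in at most three nodes, its \emph{terminals}. We list the terminals in clockwise order. A \emph{bare} filling is just a vertex or an edge.

Let $\Delta$ be a disc. A \emph{rearrangement of $G$ in $\Delta$} is a graph obtained by changing the plane incidence graph inside $\Delta$ in any way. Each node or cell placed in $\Delta$ carries either a bare filling or a filling taken from $\Delta$, with its clockwise order and its edges to $Z$ retained.

\begin{lemma}\label{lem.rearr}
In Lemma~\ref{lem.chart} there is a disc $\Delta$, avoiding the outer face of $Q$, with the following properties, where $s=2\lfloor ck\rfloor$.
\begin{description}
\item{(a)} $\Delta$ contains disjoint nested cycles $C_1,\ldots,C_s$ of $P$, with $C_1$ innermost, $s$ disjoint paths of $P$ from $C_1$ to $C_s$, and a node $v$ inside $C_1$.
\item{(b)} Every rearrangement of $G$ in $\Delta$ is in $\cA$.
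\end{description}
\end{lemma}

The proof uses the Unique Linkage Theorem~\cite{RS21}: \emph{if $p$ disjoint paths cover all the vertices of a graph, and no other $p$ disjoint paths join the same pairs of ends, then the tree-width of the graph is bounded in terms of $p$.}

\begin{proof}
By~\cite{RS20} there is a finite family $\mathcal H$ of graphs such that a graph is outside $\cA$ exactly when it contains a subdivision of a member of $\mathcal H$. Let $h$ be the largest order of a member. The \emph{type} of a filling is the set of its minors with at most $h+3+|Z|$ vertices, rooted at its terminals and at $Z$. There are boundedly many types. Say that a type \emph{occurs} in a region if some filling with a terminal there has that type, for some cyclic shift of its terminals.

Draw the wall as a regular brick pattern in a square. Let $q$ be a large constant, fixed in Step 2, and divide the square into $q^2$ equal subsquares. If one of them lacks a type which occurs in the square, pass to that subsquare and repeat. After boundedly many steps we reach a square, rescaled as $[0,1]^2$, such that every type occurring in it occurs in each of its $q^2$ subsquares. The bricks now have size $O(1/k)$. Put $\Delta=[\frac13,\frac23]^2$. Then (a) holds.

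Suppose that a rearrangement contains a subdivision $M$ of some $H\in\mathcal H$. We show that $H$ is a minor of $G$, which proves (b).

\medskip
\emph{Step 1: a small cut round $\Delta$.} Call a filling \emph{special} if it contains an edge of $M$ incident with a branch vertex or with $Z$, or if it supplies an isolated vertex of $M$. There are boundedly many special fillings. The filling of any other cell meets $M$ only in paths between terminals. Replace it by the clique on its terminals, and adjust $M$ accordingly.

Delete from $M$ the branch vertices, $Z$, and the vertices of special fillings. What remains is a union $\Lambda$ of boundedly many disjoint paths. Let $b$ be a large constant. Since $k$ is large, we can choose disjoint nested cycles $D_1,\ldots,D_{b(b+1)}$ of the wall round $\Delta$ in $[0,1]^2$, with $D_1$ outermost, whose annulus contains no deleted vertex and no end of $\Lambda$. Reroute $\Lambda$ in its union with these cycles, keeping its ends, so as to use as few edges off the cycles as possible.

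In this union delete the cycles which miss $\Lambda$. In each other $D_i$ contract all edges, except for one between each two consecutive components of $\Lambda\cap D_i$. In the resulting minor $\Lambda$ covers every vertex. Any other set of paths with the same ends would omit one of its edges, and so would lift to a better rerouting. Hence this minor has tree-width at most a constant $w$, independent of $b$.

If $b$ disjoint subpaths of $\Lambda$ each met $D_1,\ldots,D_b$, then the unions of one subpath and one cycle would form a bramble of order at least $b/2$ in the minor. We exclude this by fixing $b>2w+2$.

Let $\mu(i)$ be the largest number of disjoint paths of $M$ in the annulus from $D_1$ to $D_i$. This is non-increasing and $\mu(b)<b$, so for some $i$ we have $\mu(i)=\mu(i+b)=:\mu<b$. By the planar form of Menger's theorem, there is a simple closed curve $\gamma$ round the annulus, between $D_1$ and $D_i$, which meets $M$ in exactly $\mu$ vertices. These vertices have disjoint paths inside $\gamma$ to $D_{i+b}$. Suppress the vertices of degree 2 outside the special fillings. The part of $M$ inside $\gamma$ is then described by a plane \emph{pattern} of bounded size, made of special fillings, edges, and the $\mu$ boundary vertices.

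\medskip
\emph{Step 2: finding the pattern in $G$.} We use the following consequence of Menger's theorem. Take two sets of $j$ vertices, and $j$ disjoint cycles. Suppose that from each set there are $j$ disjoint paths, each meeting all the cycles. Then the union of these paths and cycles contains $j$ disjoint paths between the two sets.

Using $D_{i+1},\ldots,D_{i+b}$ and vertical paths of the wall, we can thus link the $\mu$ vertices on $\gamma$ to $\mu$ prescribed, evenly spaced wall vertices at the top of $\Delta$. The linking paths lie between $\gamma$ and $\Delta$.

For each special filling in the pattern reserve a small box in $\Delta$, with the boxes far apart. Fix $q$ so large that the middle third of each box contains a subsquare. Then the middle of the box has a filling of $G$ of the required type, with $j\le3$ terminals say. Since $\KD$ is 3-connected, these terminals have disjoint paths in $P$ to the boundary of the box. So we can link them inside the box to $j$ prescribed, evenly spaced wall vertices at its top. These paths use no edge between two of the terminals.

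By planarity each of these linkages preserves cyclic order. For each of the boundedly many possible patterns and cyclic shifts, draw the pattern in $\Delta$, with the boxes in place of the fillings and with the prescribed points of attachment. Represent its nodes by disjoint polygonal trees and its edges by polygonal arcs, meeting the boxes and the top of $\Delta$ at right angles. For large $k$ the bricks are much smaller than the gaps in these finitely many drawings, so the drawings can be traced in the wall outside the boxes.

In $G$ keep the outer part, the components of $G-Z$ not meeting $K$, and the special fillings outside $\gamma$. Contract each chosen filling to the rooted minor which $M$ requires, and contract the filling of every other cell to a clique on its terminals. The part of $M$ outside $\gamma$, with the linkages and the traced drawing, now exhibits $H$ as a minor of $G$.
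\end{proof}

\section{Proof of the upper bound}
\label{sec.upper}

The idea is that a graph of large tree-width contains a tall slice. We remove the slice, close the gap, and reassemble its fillings into a separate piece. By Lemmas~\ref{lem.tail} and~\ref{lem.close} there are far more such pieces than tall slices, and by Lemma~\ref{lem.rigid} there is little double-counting.

Let $a_n$ be $|\cA_n|$ in the labelled case and $|\tA_n|$ in the unlabelled case. In the unlabelled case all objects below are taken up to isomorphisms preserving their marked vertices, including an ordering of $Z$. In the labelled case new vertices get the labels $n+1,n+2,\ldots$\,. In both cases a bounded number of marks can be chosen in at most $n^C$ ways. Every graph in $\cA$ has a vertex of bounded degree, so
\begin{equation}\label{eqn.an}
a_{n+1}\le(n+1)^Ca_n.
\end{equation}

Let $n$ be large and $k=\lceil C_0n^{1/4}(\log n)^{3/4}\rceil$. Call an $n$-vertex graph $G\in\cA$ \emph{bad} if $\tw(G)\ge k$. For each bad graph fix the objects given by Lemmas~\ref{lem.chart} and~\ref{lem.rearr}. The \emph{level} of a vertex of $Q$ is its distance from $v$. Let $L=\lfloor s/10\rfloor$, and let $\rho+3$ be the least level of a node of $C_{s/2}$.

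A path of $Q$ can meet $P$ only at nodes, so it needs at least two steps to pass from one cycle $C_i$ to the next. Hence $\rho\ge s-5$, all vertices of level at most $\rho+s$ are inside $C_s$, and $v$ has depth at least $\rho+s$.

\begin{lemma}\label{lem.faces}
At most $n^Ce^{-c\sqrt k}a_n$ bad graphs have a white vertex of degree at least $L$ and level at most $\rho+30$.
\end{lemma}

\begin{proof}
Such a vertex gives a face of $P$ in $\Delta$, bounded by an induced cycle of at least $L$ deep nodes. For each partition of the integer $\lfloor L/2\rfloor$, choose a set $X$ of nodes of the cycle whose maximal runs have the parts as their sizes. Add a new vertex adjacent to $X$. This is a rearrangement in $\Delta$, so the new graph is in $\cA$.

Mark the new vertex, $Z$, $o$ and three vertices of $K$. We then recover $G$, $K$ and $X$. By Lemma~\ref{lem.rigid}(a) we also know which pairs in $X$ share a cell, and so we recover the partition. There are at least $e^{c\sqrt k}$ partitions, and the lemma follows from~(\ref{eqn.an}).
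\end{proof}

Closing the gap must not create short cycles. We therefore need a slice whose two sides are well separated from each other outside it.

\begin{lemma}\label{lem.free}
The hull of $v$ of radius $\rho$ contains a $1$-slice $S$, with base on the boundary of the hull and apex at a level $a<\rho-L$, such that:
\begin{description}
\item{(a)} each side has one vertex at each level from $a$ to $\rho$, and at most two further vertices;
\item{(b)} below level $\rho$, no descending edge leaves the left side outside $S$;
\item{(c)} no path of length at most $4$ avoiding the interior of $S$ joins the right side to a vertex of the left side with level in $[a+5,\rho-5]$.
\end{description}
\end{lemma}

\begin{proof}
The hull lies inside $C_{s/2}$, and up to level $\rho$ its distances from $v$ are those of $Q$. Apply the slice decomposition to it. Call a piece \emph{tall} if its apex has level less than $\rho-L$. We claim that there are at least six tall pieces.

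Suppose not. For each tall piece in turn, start on its left side at level $\rho-L$, climb to the base, cross it, and descend the right side to level $\rho-L$. The two paths bounding any other piece have merged by this level. So these walks join up into a closed walk which winds once round $v$. It has length at most $5(2L+5)$, and all its levels are at least $\rho-L$.

This walk meets a shortest path from $v$ to $C_{s/2}$, and does so within distance $L+3$ of $C_{s/2}$. It therefore stays within distance $6L+16<s-2$ of $C_{s/2}$, and so lies between $C_1$ and $C_s$. It must then meet each of the $s$ disjoint paths from $C_1$ to $C_s$ at a node. So its length is at least $2s>5(2L+5)$, a contradiction.

Let $S$ be a tall piece whose apex has the greatest level $a$. Above level $a$ the two sides of each tall piece are disjoint. In particular $S$ is not glued to itself, so it is a 1-slice in $Q$, and (a) and (b) hold by construction. A path as in (c) has all its levels strictly between $a$ and $\rho$. It must go round $v$ through each of the other tall pieces, using an interior edge of each. So its length is at least 5.
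\end{proof}

Form a new dissection $Q_0$ as follows. Delete the interior of $S$. Identify the two sides of $S$, level by level, from level $a+5$ to level $\rho-5$; we call the resulting path the \emph{seam}. Two holes remain, each bounded by a cycle of length between 10 and 14, and we cap them. Put single edges in the new squares, and keep the other cells and $E_0$. Call the resulting graph $K_0$.

\begin{lemma}\label{lem.zip}
The dissection $Q_0$ is irreducible, $K_0$ is simple and $3$-connected, and the construction gives a fine chart of $K_0$. If the vertices added in the caps are deleted, then distances from $v$ up to $\rho$ are the old levels, and the seam is part of the leftmost descending path from its top edge.
\end{lemma}

\begin{proof}
Consider a cycle of length at most 4 before capping, and break it at its seam vertices. By Lemma~\ref{lem.free}(c), each part lifts to a walk in $Q$ with both ends on the same side of $S$. By Lemma~\ref{lem.free}(b) and the argument for $(*)$, the cycle cannot leave the seam on both the left and the right. So it lifts to a cycle of $Q$, and bounds a face. Capping preserves this property. Thus $Q_0$ is irreducible, and hence $K_0$ is simple.

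Suppose that $X$ is a minimal separating set in $\KD_0$ with $|X|\le2$. Each vertex of $X$ has neighbours in two components. This is impossible for a deep node, as its rim stays connected when one vertex is deleted. But $\KD$ and $\KD_0$ differ only within the hull, which in each of them is a connected subgraph of deep nodes. So $X$ also separates $\KD$, a contradiction. By Lemma~\ref{lem.local}(a), $K_0$ is 3-connected.

Finally, we identified only vertices of equal level, and a descending path which used to enter $S$ may follow a side of $S$ instead. So the distances are as stated, and Lemma~\ref{lem.free}(b) shows that the seam is leftmost.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.upper}]
Consider a bad graph $G$ not counted in Lemma~\ref{lem.faces}. Rebase $S$, and let $T$ be its tree and $\pi$ its profile. The tree has at most $Cn$ vertices, and some label is at most $-L$.

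Let the \emph{stock} $\sigma$ consist of three lists: the fillings of the squares of $S$; the fillings of its hexagons; and the fillings of the nodes in its interior or on the right copy of the seam. The order in each list, and the first terminal of each filling, are given by a fixed rule for traversing a rooted plane graph. The third list has between $\beta-C$ and $\beta$ entries.

Let the \emph{remnant} $G^-$ be $G$ with the stock removed, and with bare unlabelled vertices in place of the nodes on the right copy of the seam. As part of $G^-$ we record $Z$ and the list of nodes round the boundary of $S$, but not the chart.

The triple $(G^-,\sigma,T)$ determines $G$. Let $\mathcal D$ be the set of triples $(G^-,\sigma,\pi)$ which arise. By~(\ref{eqn.tail}), the number of graphs under consideration is at most
\begin{equation}\label{eqn.count1}
n^C\exp\big(-c(k^4/n)^{1/3}\big)\sum_{(G^-,\sigma,\pi)\in\mathcal D}\tau(\pi).
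\end{equation}
We claim that
\begin{equation}\label{eqn.count2}
\sum_{(G^-,\sigma,\pi)\in\mathcal D}\tau(\pi)\le n^Ca_n.
\end{equation}

\emph{The construction.} For each triple in $\mathcal D$ fix one graph $G$ which gives it, with its chart, and form $Q_0$. The nodes of the seam keep the fillings of their left copies, and the caps get bare fillings. Next choose one of the at least $\tau(\pi)/n^C$ rooted closed dissections $Q_1$ from Lemma~\ref{lem.close}. Fill its squares, hexagons and black vertices in order from $\sigma$, using bare fillings for the boundedly many places left over. Let $G'$ be the whole graph so formed, in which both pieces keep their edges to $Z$.

We may draw the new piece in a small disc in $\Delta$. So $G'$ is a rearrangement of $G$ in $\Delta$, and $G'\in\cA$. It has between $n$ and $n+C$ vertices. The cells in $Q_1$ form a graph $K_1$ with a closed chart, in which we specify a black vertex on no hexagon. Every node of $K_1$ has a rim, so $K_1$ is 3-connected by Lemma~\ref{lem.local}. Both $K_0$ and $K_1$ are torsos of $G'-Z$.

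\medskip
\emph{Recovering the data.} Suppose that we are given $G'$, the set $Z$, three vertices and the specified vertex of each of the two torsos, the vertex $v$, and the values of $\rho$, $a$, $\pi$ and the lengths of the lists. There are at most $n^C$ choices for this extra information. It determines $K_0$ and $K_1$. By Lemma~\ref{lem.rigid}(b), after choosing a root and an orientation we know $Q_1$ with all its fillings, and hence $\sigma$.

In $Q_0$ each cap shortens distances from $v$ by at most 7. So $v$ has depth at least $\rho+s-14$, and white vertices within distance $\rho+11$ of $v$ have degree at most $2L+1$. Apply Lemma~\ref{lem.rigid}(c) with $r=\rho+10$ and $m=2L+1$. It shows that all constructions consistent with our information have the same dissection and cells within distance $\rho+10$ of $v$, up to reflection.

Choose the orientation, the two caps, the base of $S$ and the top edge of the seam, in at most $n^C$ ways. By Lemma~\ref{lem.zip} we now know the whole seam, and on which side of it each incident cell lies. Remove the new piece and the caps, and split the seam. This recovers $G^-$.

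Thus each $G'$ comes from at most $n^C$ choices of $(G^-,\sigma,\pi,Q_1)$, and~(\ref{eqn.count2}) follows from~(\ref{eqn.an}). Combining Lemma~\ref{lem.faces} with~(\ref{eqn.count1}) and~(\ref{eqn.count2}), we obtain
\[ \pr(\tw(R_n)\ge k)\le n^C\Big(e^{-c\sqrt k}+\exp\big(-cC_0^{4/3}\log n\big)\Big). \]
Here $c$ and $C$ do not depend on $C_0$. Taking $C_0$ large completes the proof.
\end{proof}

\section{Proof of the lower bound}
\label{sec.lower}

We shall see that small tree-width would force a ball of small radius to contain too many faces. In this section trees have only squares and forks. For trees with $N$ vertices put
\[ \lambda=(\log N)^2,\qquad r=\lfloor N^{1/4}\lambda^{-3/4}\rfloor, \]
and call a probability \emph{negligible} if it is at most $N^Ce^{-c\lambda}$. The constants are now absolute, and $N$ is large.

\begin{lemma}\label{lem.regular}
Let $T$ be uniform among the trees with a given profile, having $N$ vertices. Except with negligible probability, the following hold for each integer $j$ with $2\le j\le r/2$.
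\begin{description}
\item{(a)} At most $j^4\lambda^2$ vertices have label within $j$ of the least label.
\item{(b)} For some $i$ there is a connected subtree with all labels at least $i$, which contains at least $cr^2j^2/\lambda$ leaves of $T$ with label at most $i+j$.
\end{description}
\end{lemma}

\begin{proof}
Let there be $a$ forks at even depth and $b$ at odd depth. Both numbers are of order $N$, and by Lagrange inversion the number of trees is $\frac1a\binom{2a}{b}\binom{2b}{a-1}$. Consider the branching process in which the root is a fork, and each other vertex is independently a fork with probability $p=b/2a$ at odd depth and $p'=(a-1)/2b$ at even depth. It has the given profile with probability at least $1/(a(2a+1)(2b+1))$, and it is then distributed as $T$. So it suffices to find negligible bounds for this process.

We have $4pp'=1-1/a$. Hence $p,p'\ge\frac15$, one of them is at most $\frac12$, and from any vertex the mean sizes of the next $N$ generations lie between $c$ and $C$. The mean number of descendants in a given generation whose label sequence has a given property is the mean size of that generation times the probability of the property for simple random walk.

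Take the subtree at a non-root vertex, measuring labels and depths from that vertex. For $2\le j\le u\le r$, let $Y$ count the leaves of depth at most $2u^2$ and label at most $-u+j$ whose label sequences stay above $-u$. We claim that
\begin{equation}\label{eqn.moments}
\E Y\ge cj^2,\qquad \E Y^2\le Cu^2j^4.
\end{equation}
Let $1\le e\le j$, and let $t\in[u^2,2u^2]$ have the same parity as $u-e$. By reflection, the walk stays above $-u$ and is at $-u+e$ at time $t$ with probability at least $ce/u^2$. Summing gives the first bound. From any starting point the killed walk makes on average at most $Cj^2$ visits to $(-u,-u+j]$. Summing over the last common ancestor of two leaves gives the second bound. In particular, taking $j=2$ in~(\ref{eqn.moments}),
\begin{equation}\label{eqn.dip}
\pr(\mbox{some label is at most }-u+2)\ge c/u^2.
\end{equation}

(a) Fix a possible least label $i$, and call a vertex \emph{low} if its label is in $[i,i+j]$. From that interval the walk passes below $i$ within $(j+1)^2$ steps with probability at least $c$. So the probability is negligible that some path of length at most $N$ from the root has $j^2\lambda$ low vertices and no label below $i$.

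For each $e$, explore the process up to the set of low vertices with exactly $e$ low proper ancestors. The subtrees at these vertices are independent. If there are at least $j^2\lambda$ of them, then by~(\ref{eqn.dip}) the probability that none passes below $i$ is at most $e^{-c\lambda}$. A union bound over $i$, $j$ and $e$ gives (a).

(b) Take $u=r$. The process survives for $r^2/\lambda$ generations with probability at most $C\lambda/r^2$, by Kolmogorov's estimate applied to alternate generations. The probability that a label at most $-r/2$ appears sooner is negligible. So $\pr(Y>0)\le C\lambda/r^2$. For a small enough $c$, the values of $Y$ below $cr^2j^2/\lambda$ therefore contribute at most half of $\E Y$. By~(\ref{eqn.moments}) and the Cauchy--Schwarz inequality,
\[ \pr(Y\ge cr^2j^2/\lambda)\ge c/r^2. \]
By~(\ref{eqn.depth}), except with negligible probability $T$ has depth at most $(\lambda N)^{1/2}$, and so has a generation of size at least $\frac12(N/\lambda)^{1/2}\ge\frac12\lambda r^2$. If a given generation of the process is this large, the probability that all its subtrees fail is at most $e^{-c\lambda}$. A union bound over $j$ and the generations gives (b).
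\end{proof}

Call a tree \emph{regular} if it satisfies (a) and (b). Let $K$ be a 3-connected planar graph. Take the closed chart whose cells are its edges, with dissection $Q$. Each vertex $v$ of $Q$ has a non-neighbour of the other colour, so some vertex $A$ is at distance at least 3 from $v$. Cut the sphere open along a leftmost descending path from $A$ to $v$. The result is a 1-slice: it is irreducible because a shortest path of length at least 3 does not fit in a square. Rebase it, and let $T_v$ be its tree. This tree has $N=2|E(K)|-1$ vertices, its leaves are the faces of $Q$, and it determines $Q$.

\begin{lemma}\label{lem.det}
If $T_v$ is regular for every $v$, then $\tw(K)\ge cN^{1/4}\lambda^{-9/4}$.
\end{lemma}

\begin{proof}
We first transfer the labels of $T_v$ to $Q$. Shift them so that the least label is 0. In the slice of a tree vertex $t$, with base $A_tB_t$, give $B_t$ the label of $t$ as its \emph{value}. Give $A_t$ this value plus 3, and let the values fall by 1 at each step along the sides.

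On passing from a fork $t$ to a child, the only value which changes is that of $B_t$, which rises by 2 or 4. That vertex is then on the left side of every later slice containing it, so its value does not change again. Let $\phi(x)$ be the first value given to $x$, using the left copy for a vertex on the cut. Then:
\begin{itemize}
\item $\phi(v)=0$, and every other vertex has a neighbour with smaller $\phi$;
\item $\phi(x)$ is within $C$ of the label of $t$, if $x=B_t$ or if $t$ is a square containing $x$.
\end{itemize}
In particular $\phi$ changes by at most $C$ along each edge.

Let $j=\tw(K)$. We may assume that $j$ is less than a small constant times $r$. By~\cite{ST}, see also~\cite{DPBF}, $K$ has an optimal branch decomposition in which every separation is cut out by a cycle of $Q$. These cycles have length at most $2(j+1)$. Taking the union of the cycles at each vertex of the decomposition tree, we get a tree-decomposition of $Q$ whose bags have diameter at most $Cj$.

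Apply (b) to some $T_v$. The vertices $B_t$, for $t$ in the subtree given by (b), span a connected subgraph $U$ of $Q$ on which $\phi\ge i-C$. Let $t$ and $t'$ be two of the leaves counted in (b), and take paths from $B_t$ and $B_{t'}$ to $v$ along which $\phi$ decreases. These two paths and $U$ meet pairwise, so some bag meets all three. On this bag $\phi\ge i-Cj$. Each path starts with $\phi\le i+j+C$, so it reaches the bag within $Cj$ steps.

Thus all the faces counted in (b) lie within distance $Cj$ of a single vertex $v'$. In the tree $T_{v'}$ their labels are therefore within $Cj$ of the least label. By (a) for $T_{v'}$,
\[ cr^2j^2/\lambda\le(Cj)^4\lambda^2. \]
Hence $j\ge cr\lambda^{-3/2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.lower}]
Whp $R_n$ has a component with $n-o(n)$ vertices (see~\cite{McD21}), and whp a random connected labelled planar graph has a 3-connected component of linear order~\cite{GNR}, see also~\cite{FP}. So whp $R_n$ has a torso $K$ with at least $cn$ vertices. A torso is a minor, and $\lambda^{9/4}=(\log N)^{9/2}$. By Lemma~\ref{lem.det} it suffices to show that only $o(|\cP_n|)$ graphs $G\in\cP_n$ have such a torso with some $T_v$ not regular.

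We count as in Section~\ref{sec.upper}, with $Z$ empty. The graph $G$ is determined by $T_v$, the lists $\sigma$ of fillings of the edges and vertices of $K$, and the union $G^-$ of the components not meeting $K$. Let $\pi$ be the profile of $T_v$; then $K$ has between $\beta-1$ and $\beta+1$ vertices. By Lemma~\ref{lem.regular}, each triple $(G^-,\sigma,\pi)$ accounts for at most $n^Ce^{-c(\log n)^2}\tau(\pi)$ graphs $G$.

On the other hand, fill the closed dissections of Lemma~\ref{lem.close} from $\sigma$, using bare fillings for the places left over, and add $G^-$. For each triple this gives at least $\tau(\pi)/n^C$ constructions of a planar graph with between $n$ and $n+C$ vertices. By Whitney's theorem each graph is constructed at most $n^C$ times in all. So by~(\ref{eqn.an}) the sum of $\tau(\pi)$ over the triples is at most $n^C|\cP_n|$, and the theorem follows.
\end{proof}

\section{Concluding Remarks}
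\label{sec.concl}

We have seen that $1/4$ is the largest exponent for the typical tree-width in a proper minor-closed class. The upper bound needed no estimate for $|\cA_n|$ beyond~(\ref{eqn.an}). Large tree-width itself provides a region in which the class imposes no constraint beyond planarity, and inside that region we can count.

Three questions remain. First, can the logarithmic factors be removed? The factor in Theorem~\ref{thm.upper} pays for the polynomial number of marks, and we expect $\tw(R_n)/n^{1/4}$ to be bounded in probability. Second, for which classes is the exponent $1/4$ attained, and which smaller exponents occur? Third, our lower bound is for labelled planar graphs only. Labels were used only to find a large torso, so the same bound would hold for unlabelled planar graphs if whp they have a 3-connected component of linear order.

\begin{thebibliography}{99}

\bibitem{AA} L.~Addario-Berry and M.~Albenque. The scaling limit of random simple triangulations and random simple quadrangulations, \emph{Ann. Probab.} {\bf 45} (2017).

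\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas. A separator theorem for nonplanar graphs, \emph{J. Amer. Math. Soc.} {\bf 3} (1990).

\bibitem{BG1} J.~Bouttier and E.~Guitter. Planar maps and continued fractions, \emph{Comm. Math. Phys.} {\bf 309} (2012).

\bibitem{BG2} J.~Bouttier and E.~Guitter. On irreducible maps and slices, \emph{Combin. Probab. Comput.} {\bf 23} (2014). arXiv:1303.3728.

\bibitem{CFGN} G.~Chapuy, \'E.~Fusy, O.~Gim\'enez and M.~Noy. On the diameter of random planar graphs, \emph{Combin. Probab. Comput.} {\bf 24} (2015). arXiv:1203.3079.

\bibitem{CS} P.~Chassaing and G.~Schaeffer. Random planar lattices and integrated superBrownian excursion, \emph{Probab. Theory Related Fields} {\bf 128} (2004).

\bibitem{DH} E.D.~Demaine and M.~Hajiaghayi. Linearity of grid minors in treewidth with applications through bidimensionality, \emph{Combinatorica} {\bf 28} (2008).

\bibitem{DPBF} F.~Dorn, E.~Penninkx, H.L.~Bodlaender and F.V.~Fomin. Efficient exact algorithms on planar graphs: exploiting sphere cut decompositions, \emph{Algorithmica} {\bf 58} (2010).

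\bibitem{DG} Y.~Dourisboure and C.~Gavoille. Tree-decompositions with bags of small diameter, \emph{Discrete Math.} {\bf 307} (2007).

\bibitem{FP} N.~Fountoulakis and K.~Panagiotou. 3-connected cores in random planar graphs, \emph{Combin. Probab. Comput.} {\bf 20} (2011).

\bibitem{FPS} \'E.~Fusy, D.~Poulalhon and G.~Schaeffer. Dissections, orientations, and trees, with applications to optimal mesh encoding and to random sampling, \emph{ACM Trans. Algorithms} {\bf 4} (2008).

\bibitem{GNR} O.~Gim\'enez, M.~Noy and J.~Ru\'e. Graph classes with given 3-connected components: asymptotic enumeration and random graphs, \emph{Random Structures Algorithms} {\bf 42} (2013).

\bibitem{GST} P.A.~Golovach, G.~Stamoulis and D.M.~Thilikos. Combing a linkage in an annulus, \emph{SIAM J. Discrete Math.} {\bf 37} (2023).

\bibitem{KTW} K.~Kawarabayashi, R.~Thomas and P.~Wollan. A new proof of the flat wall theorem, \emph{J. Combin. Theory Ser. B} {\bf 129} (2018).

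\bibitem{Kor} T.~Korhonen. A single-exponential time 2-approximation algorithm for treewidth, \emph{Proc. 62nd FOCS} (2021).

\bibitem{LP} J.-F.~Le Gall and F.~Paulin. Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere, \emph{Geom. Funct. Anal.} {\bf 18} (2008).

\bibitem{LT} R.J.~Lipton and R.E.~Tarjan. A separator theorem for planar graphs, \emph{SIAM J. Appl. Math.} {\bf 36} (1979).

\bibitem{McD21} C.~McDiarmid. Pendant appearances and components in random graphs from structured classes, arXiv:2108.07051, 2021.

\bibitem{MR} C.~McDiarmid and B.~Reed. On the maximum degree of a random planar graph, \emph{Combin. Probab. Comput.} {\bf 17} (2008).

\bibitem{RS13} N.~Robertson and P.D.~Seymour. Graph minors XIII. The disjoint paths problem, \emph{J. Combin. Theory Ser. B} {\bf 63} (1995).

\bibitem{RS20} N.~Robertson and P.D.~Seymour. Graph minors XX. Wagner's conjecture, \emph{J. Combin. Theory Ser. B} {\bf 92} (2004).

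\bibitem{RS21} N.~Robertson and P.D.~Seymour. Graph minors XXI. Graphs with unique linkages, \emph{J. Combin. Theory Ser. B} {\bf 99} (2009).

\bibitem{RST} N.~Robertson, P.~Seymour and R.~Thomas. Quickly excluding a planar graph, \emph{J. Combin. Theory Ser. B} {\bf 62} (1994).

\bibitem{SST} I.~Sau, G.~Stamoulis and D.M.~Thilikos. A more accurate view of the Flat Wall Theorem, \emph{J. Graph Theory} {\bf 107} (2024). arXiv:2102.06463.

\bibitem{ST} P.D.~Seymour and R.~Thomas. Call routing and the ratcatcher, \emph{Combinatorica} {\bf 14} (1994).

\end{thebibliography}
\end{document}
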